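\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{indentfirst}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\gm}{\mathbf{G}_{\mathrm m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\et}{\text{\rm \'et}}
\newcommand{\fppf}{\text{\rm fppf}}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Tors}{Tors}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
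\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Witt root stacks and wild torsors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
To a regular scheme of mixed characteristic and a normal crossing divisor we attach a canonical tower of regular algebraic stacks birational to it. These stacks are defined by the Witt polynomials. They are universal among stacky modifications whose stabilizers in characteristic $p$ have no point of order $p$, as root stacks are among tame ones. We prove that a torsor under an arbitrary finite flat group scheme extends to the tower exactly when its \'etale quotient is tame along the divisor and unramified at the other points of codimension one. As applications, the flat cohomology of the tower computes the $p$-adic \'etale cohomology of the generic fiber, and every regular projective flat scheme over $\Z_p$ has a tower of regular finite flat covers with perfectoid limit.
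\end{abstract}


\section{Introduction}

Let $X$ be a regular scheme, flat over $\Z$, let $G$ be a finite flat $X$-group scheme, and let $P$ be a $G$-torsor over a dense open subset of $X$. Usually $P$ does not extend to $X$. Is there a canonical way to modify $X$ so that it does?

For tame torsors the answer is known. The case of \'etale groups goes back to Abhyankar and to Grothendieck and Murre \cite{gm}. For general $G$, tameness was defined by Chinburg, Erez, Pappas and Taylor \cite{cept}, and in terms of stacks by Abramovich, Olsson and Vistoli \cite{aov}. Gillibert and Zhao \cite[Theorem~1.1]{gz} proved that a torsor on the complement of a normal crossing divisor $D$ extends to a tame cover exactly when it extends to a torsor for Kato's log flat topology. By work of Talpo and Vistoli \cite{tv} and of Mehidi \cite{meh1}, this amounts to extending it to a root stack of $(X,D)$. Root stacks also serve for maps to arbitrary tame stacks. This is the valuative criterion of Bresciani and Vistoli \cite{bv}, which Mehidi \cite{meh2} has recently carried over to log regular schemes of any dimension.

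This theory stops at linearly reductive stabilizers. The inertia groups of a log flat torsor are diagonalizable \cite[Prop.~3.2]{gz}, so that root stacks are of no help as soon as $G$ degenerates to $\alpha_p$ (see Example~\ref{ex:alpha}, and \cite[\S3.3]{meh2} for a general statement). Yet such groups are the typical integral models of $p$-groups, and they occur in the $p$-torsion of supersingular abelian schemes. We are thus led to two questions.

\begin{enumerate}
\item What should replace root stacks when the inertia is not linearly reductive?
\item Which torsors extend to these new objects?
\end{enumerate}

We answer both for every \emph{pair} $(X,D)$. By this we mean that $X$ is a noetherian excellent regular scheme, flat over $\Z$, that the Frobenius of $X\otimes\F_p$ is finite for every prime $p$, and that $D$ is a normal crossing divisor, possibly empty. Regular flat schemes of finite type over $\Z$ or $\Z_p$ are examples. The fibers $X\otimes\F_p$ are not required to have normal crossings.

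For each integer $N\geq1$ we construct a stack $X_N$, the $N$-th \emph{Witt root stack} of the pair. Suppose for instance that $D$ is empty and $N=p^n>1$. A normal $X$-scheme $T$, flat over $\Z$, maps to $X_N$ when, \'etale locally on $T$, every function on $X$ can be written as
$$
b_0^{p^n}+p\,b_1^{p^{n-1}}+\dots+p^nb_n,
$$
and $0$ can be so written with $b_1$ invertible. In characteristic $p$, this condition would say that $T\to X$ factors through the $n$-th power of Frobenius. In mixed characteristic it defines a stack which is regular and flat over $X$, like the Frobenius cover, but which is birational to $X$.

Given a point $\eta\in X$ of codimension one, let $G^0$ be the identity component of $G$ over the strict henselization of $\cO_{X,\eta}$. Over the fraction field of this ring, $P^{\et}_\eta:=P/G^0$ is a torsor under a constant group. We call an algebraic stack with finite diagonal \emph{weakly tame} if, for every prime $p$, its geometric stabilizers in characteristic $p$ have no point of order $p$. Tame stacks are weakly tame, but a weakly tame stack may have any infinitesimal group scheme as a stabilizer.

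\begin{theorem}
\label{thm:intro}
Let $(X,D)$ be a pair. The stacks $X_N$ form a projective system, functorial in the pair. Each $X_N$ is regular, proper and flat over $X$, has finite diagonal and coarse moduli space $X$, and is isomorphic to $X$ over $X[1/N]\setminus D$. Let $U\subseteq X$ be an open subset containing $X_\Q\setminus D$.
\begin{enumerate}
\item[$(i)$] Let $G$ be any finite flat group scheme over $X$. A $G$-torsor $P$ over $U$ extends to some $X_N$ if and only if, for each point $\eta\notin U$ of codimension one, $P^{\et}_\eta$ is tamely ramified when $\eta\in D$ and unramified when $\eta\notin D$. The extension is unique up to unique isomorphism.
\item[$(ii)$] Let $\cY$ be a normal algebraic stack, proper over $X$, with finite diagonal and coarse moduli space $X$, such that $\cY_U\to U$ is an isomorphism. Some $X_N\to X$ factors through $\cY$ if and only if $\cY$ is weakly tame and its stabilizers over $X\setminus D$ are connected.
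\end{enumerate}
\end{theorem}

Thus the connected part of $G$ never obstructs the extension of a torsor, however wild the corresponding field extension may be. This yields an Abhyankar lemma for wild torsors (Corollary~\ref{cor:abhyankar}), and a valuative criterion in any dimension for weakly tame stacks (Corollary~\ref{cor:valuative}).

Here are two further consequences. The first is an analogue at $p$ of the comparison, due to Fujiwara and Kato, between Kummer \'etale cohomology and the cohomology of the open part \cite[\S7]{illusie}. If $X$ is a $\Z_{(p)}$-scheme and $D$ is empty, then by Theorem~\ref{thm:cohomology}
$$
\varinjlim_n H^i_{\fppf}(X_{p^n},\mu_{p^k})\simeq H^i_{\et}(X[1/p],\mu_{p^k})\qquad\text{for all } i \text{ and } k.
$$
The second does not mention stacks.

\begin{theorem}
\label{thm:intro2}
Let $O$ be a complete discrete valuation ring of mixed characteristic $(0,p)$ with perfect residue field, and let $X$ be a regular scheme, projective and flat over $O$.
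\begin{enumerate}
\item[$(i)$] There is a tower $\dots\to X^{(2)}\to X^{(1)}\to X$ of finite flat surjective morphisms of regular schemes whose limit has, Zariski locally on $X$, perfectoid $p$-adic completion.
\item[$(ii)$] Given an \'etale Galois cover of $X[1/p]$ whose group is a $p$-group, there is a finite flat surjective morphism $X'\to X$, with $X'$ regular, such that the pull-back of the cover extends to a torsor under a finite flat group scheme over $X'$.
\end{enumerate}
\end{theorem}

For complete regular local rings, towers as in $(i)$ are obtained by extracting roots of coordinates, and they are a basic tool in purity theorems \cite{ces,cs}. Global perfectoid towers have been constructed for special varieties, such as abelian varieties \cite{blakestad}. We do not know of an earlier construction with regular terms for a general $X$. Statement $(ii)$ is in the spirit of Childs and Hurley \cite{ch}, who sought to make wild extensions tame under a Hopf order. For cyclic covers, and base changes coming from the discrete valuation ring, this extension problem has been studied by Sa\"idi \cite{saidi} and Tossici \cite{tossici}.

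Several ideas come from elsewhere. The definition of $X_N$ was suggested by the prismatization of Drinfeld \cite{drinfeld} and of Bhatt and Lurie \cite{bl}: the Witt vector $\xi$ below is a truncated form of their distinguished elements. Our construction is elementary and does not use that theory. The relation between the Witt polynomials and perfectoid rings appears in the work of Davis and Kedlaya \cite{dk}. That ramification becomes negligible over deeply ramified rings is the principle behind the theorem of Coates and Greenberg on formal groups \cite{cg} and Andr\'e's perfectoid Abhyankar lemma \cite{andre}. We put it to work by arc descent, following \v{C}esnavi\v{c}ius and Scholze \cite{cs} and using a theorem of Ito \cite{ito}. The slicing argument for Theorem~\ref{thm:intro2} is modelled on that of Kresch and Vistoli \cite{kv}.

The paper is organized as follows. Section~\ref{sec:witt} constructs the stacks $X_N$. Section~\ref{sec:universal} proves their universal property, which is Theorem~\ref{thm:intro}~$(ii)$. Section~\ref{sec:torsors} deduces Theorem~\ref{thm:intro}~$(i)$ and ends with the applications.


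\section{Witt root stacks}
\label{sec:witt}

We fix a pair $(X,D)$. An open subset of $X$ is \emph{large} if it contains $X_\Q\setminus D$. An example is $U_N:=X[1/N]\setminus D$. A scheme or algebraic stack over $X$ is \emph{admissible} if it is locally noetherian and normal, and its generic points lie over $X_\Q\setminus D$.

\begin{lemma}
\label{lem:extension}
Let $\cM$ be an algebraic stack over $X$ with finite diagonal, let $T$ be admissible, and let $U$ be large. Then $\Hom_X(T,\cM)\to\Hom_X(T_U,\cM)$ is fully faithful. A morphism $T_U\to\cM$ extends to $T$ as soon as it extends after a smooth surjective base change $T'\to T$.
\end{lemma}

\begin{proof}
The space of isomorphisms between two morphisms is finite over $T$. Since $T$ is normal and $T_U$ is dense, its sections over $T_U$ extend uniquely to $T$. Applying this to the fiber powers of $T'$ over $T$, we get a descent datum on any extension to $T'$.
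\end{proof}

In particular, if $\cM\to X$ is an isomorphism over $U$, then a lift $T\to\cM$ is unique up to a unique isomorphism, and its existence can be checked on a smooth cover of $T$.


\subsection{The lifting condition}

Let $p$ be a prime. We write $W_{n+1}(B)$ for the ring of $p$-typical Witt vectors $(x_0,\dots,x_n)$ over a ring $B$, with Frobenius $F$, Verschiebung $V$ and Teichm\"uller lift $[\,\cdot\,]$. The map
$$
w_n:W_{n+1}(B)\to B,\qquad w_n(x)=\sum_{j=0}^np^jx_j^{p^{n-j}},
$$
is a ring homomorphism, whose image we denote by $B^{(n)}$. Recall that $w_{n-1}\circ F=w_n$, that $(Fx)_j\equiv x_j^p$ modulo $p$, and that $x\,V(y)=V(F(x)y)$.

Whenever an integer $N$ and a residue characteristic $p$ are under consideration, we write $N=p^nm$ with $m$ prime to $p$. If $p=0$ we put $n=0$, $p^n=1$, $m=N$, $W_1(B)=B$ and $w_0=\mathrm{id}$.

\begin{definition}
\label{def:perfect}
An admissible $X$-scheme $T$ is \emph{$N$-perfect} if the following holds at each of its geometric points. Let $p\geq0$ be the characteristic of the point, and let $A\to B$ be the map between the strict local rings of $X$ and $T$. Then:
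\begin{enumerate}
\item[$(1)$] the image of $A$ is contained in $B^{(n)}$;
\item[$(2)$] each branch of $D$ has an equation in $A$ whose image is of the form $s^Nw_n(v)$, with $s\in B$, $v\in W_{n+1}(B)$ and $w_n(v)\in B^\times$;
\item[$(3)$] if $n\geq1$, there is $\xi\in W_{n+1}(B)$ with $w_n(\xi)=0$ and $\xi_1\in B^\times$.
\end{enumerate}
\end{definition}

\begin{remark}
\label{rem:sorites}
By $(1)$, condition $(2)$ holds for every element of $A$ which is invertible outside $D$. An admissible scheme mapping to an $N$-perfect scheme over $X$ is $N$-perfect. Using $F$, one sees that an $N'$-perfect scheme is $N$-perfect whenever $N$ divides $N'$.
\end{remark}

Condition $(1)$ can be tested on finitely many functions. We say that $t_1,\dots,t_d\in A$ are \emph{$p$-generators} if they generate $A/p$ as an algebra over its subring of $p$-th powers. This property passes to ind-\'etale $A$-algebras.

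\begin{lemma}
\label{lem:generators}
If $t_1,\dots,t_d$ are $p$-generators of $A$, then $A=A^{(n)}[t_1,\dots,t_d]$. Hence a homomorphism $A\to B$ which sends each $t_i$ into $B^{(n)}$ sends $A$ into $B^{(n)}$.
\end{lemma}

\begin{proof}
For $0\leq j\leq n$, the $t_i$ generate $A/p$ over its $p^{n-j}$-th powers, and $A^{(n)}$ contains $p^ja^{p^{n-j}}$ for all $a\in A$. So $p^jA\subseteq A^{(n)}[t]+p^{j+1}A$. Moreover $p^nA\subseteq A^{(n)}$.
\end{proof}

Let $n\geq1$, and let $\xi\in W_{n+1}(B)$ satisfy $w_n(\xi)=0$. Since $\xi\,V^n[b]=V^n[w_n(\xi)b]=0$, the product $\xi a\in W_{n+1}$ makes sense for $a\in W_n$. We call $\xi$ \emph{primitive} if $\xi_1$ is invertible in $B/p$ and $w_0(\xi),\dots,w_{n-1}(\xi)$ are invertible in $B[1/p]$.

\begin{lemma}
\label{lem:xi}
Let $B$ be noetherian, let $n\geq 1$, and let $\xi\in W_{n+1}(B)$ satisfy $w_n(\xi)=0$.
\begin{enumerate}
\item[$(i)$] If $B$ is local of residue characteristic $p$ and $\xi_1\in B^\times$, then $w_j(\xi)^{p^{n-j}}\in pB^\times$ for $0\leq j<n$. In particular $\xi$ is primitive.
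\item[$(ii)$] If $\xi$ is primitive, then the morphism of $B$-schemes
$$
W_n\longrightarrow\Ker(w_n),\qquad a\longmapsto\xi a,
$$
is finite, injective on geometric points, and an isomorphism over $B[1/p]$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(i)$ We have $\xi_0^{p^n}=-p(\xi_1^{p^{n-1}}+p\,\xi_2^{p^{n-2}}+\cdots)$, which is the case $j=0$. The general case follows by applying this to $F^j\xi$, whose components of index $0$ and $1$ are $w_j(\xi)$ and a unit.

$(ii)$ The assertion over $B[1/p]$ is clear in ghost coordinates. Over a field of characteristic $p$ we have $\xi=V(\xi')$ with $\xi'$ invertible, so that $\xi a=V(\xi'\cdot(a_0^p,\dots,a_{n-1}^p))$ vanishes only for $a=0$. This proves injectivity.

Give the coordinate $a_j$ the degree $p^j$. As $\xi[b]a=[b]\xi a$, the component $z_j$ of $\xi a$ is homogeneous of degree $p^j$. By injectivity the $a_j$ are nilpotent in $B[a]/(z_0,\dots,z_n)$, so this ring is finite over $B$. By the graded Nakayama lemma, $B[a]$ is finite over $B[z_0,\dots,z_n]$.
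\end{proof}


\subsection{A smoothness result}
\label{subsec:smooth}

In this subsection $X=\Spec(R)$ is affine, $p\geq 0$ is fixed, and $m$ is invertible in $R$. Let $t_1,\dots,t_d\in R$, and assume that $D=\dv(t_1\cdots t_r)$ for some $r\leq d$, each of the divisors $\dv(t_1),\dots,\dv(t_r)$ being regular. Let $Z(t)$ be the affine $X$-scheme which parametrizes functions $s_i$ and Witt vectors $v_i$, $x_i$ of length $n+1$ subject to
\begin{equation}
\label{eq:Z}
t_i=s_i^N\,w_n(v_i)\ \text{ with } w_n(v_i)\text{ invertible}\quad(i\leq r),\qquad\qquad t_i=w_n(x_i)\quad(i>r).
\end{equation}
These equations are monic in the $s_i$ and the $x_{i,0}$. So $Z(t)$ is finite and free over an open subset of the affine space over $X$ whose coordinates are the remaining variables. In particular it is flat over $X$. Over $U_N$ one can solve for the last component of each Witt vector, so $Z(t)$ is smooth there.

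If $T$ is an admissible scheme, we denote by $T*Z(t)$ the normalization of $T\times_XZ(t)$ in its open part over $U_N$. Any $X$-morphism from an admissible scheme to $T\times_XZ(t)$ lifts uniquely to $T*Z(t)$. An admissible scheme which is finite over $T\times_XZ(t)$, and isomorphic to it over $U_N$, is $T*Z(t)$. We use the same notation for open subschemes of $Z(t)$.

\begin{proposition}
\label{prop:smooth}
If $T$ is $N$-perfect, then $T*Z(t)$ is smooth over $T$, and it is finite and surjective over $T\times_XZ(t)$.
\end{proposition}

\begin{proof}
We may work \'etale locally on $T$. Then there is a solution $(s_i,v_i,x_i)$ of \eqref{eq:Z} over $T$ and, if $n\geq1$, a primitive $\xi$. Near a point of characteristic $p$, this follows from Definition~\ref{def:perfect} and Lemma~\ref{lem:xi}~$(i)$. Near any other point $N$ is invertible. Condition $(2)$ then provides the $s_i$, and the Witt vectors can be chosen through their ghost components. If $n=0$ we put $\xi=0$ and $W_0=0$.

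Consider the morphism
\begin{align}
\label{eq:theta}
\theta:T\times\gm^r\times W_n^d\;&\longrightarrow\;T\times_XZ(t)\\
(g_i,a_i)\;&\longmapsto\;\big(s_i'=g_is_i,\quad v_i'=[g_i]^{-m}(v_i+\xi a_i),\quad x_i'=x_i+\xi a_i\big).\notag
\end{align}
It is well defined because $w_n([g_i]^m)=g_i^N$. By Lemma~\ref{lem:xi}~$(ii)$ it is an isomorphism over $U_N$.

We claim that $\theta$ is finite. First, $g_i^N=w_n(v_i)/w_n(v_i')$, so the $g_i^{\pm1}$ are integral over the target. Next, $\xi a_i$ equals $[g_i]^mv_i'-v_i$ or $x_i'-x_i$, so its components are integral. By Lemma~\ref{lem:xi}~$(ii)$, so are those of $a_i$.

The source of $\theta$ is smooth over $T$, hence admissible. It is therefore $T*Z(t)$. Finally $T\times_XZ(t)$ is flat over $T$, so its part over $U_N$ is dense, and $\theta$ is surjective.
\end{proof}


\subsection{Representability}
\label{subsec:rep}

Let $x\in X$ be a point of characteristic $p\geq0$. After replacing $X$ by an affine \'etale neighbourhood of $x$, we may assume that $m$ is invertible and choose $t_1,\dots,t_d$ as in subsection~\ref{subsec:smooth}, such that $t_1,\dots,t_c$ is a regular system of parameters at $x$, with $r\leq c$, and $t_{c+1},\dots,t_d$ lift a $p$-basis of the residue field $\kappa(x)$. If $p=0$ we take $d=c$. If $p>0$, the $t_i$ are $p$-generators of $\cO_{X,x}$ by Nakayama's lemma, since Frobenius is finite. Shrinking $X$, we may assume that they are $p$-generators of $R$.

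Let $X'\subseteq Z(t)$ be the closed subscheme defined by $v_i=1$ and $x_i=[x_{i,0}]$ for all $i$. Thus
\begin{equation}
\label{eq:kummer}
X'=\Spec R\big[t_1^{1/N},\dots,t_r^{1/N},t_{r+1}^{1/p^n},\dots,t_d^{1/p^n}\big].
\end{equation}
It has a single point $z$ above $x$, and $\kappa(z)$ is purely inseparable over $\kappa(x)$.

\begin{lemma}
\label{lem:chart}
The schemes $X'$ and $Z(t)$ are regular at $z$, and $Z(t)$ is $N$-perfect in a neighbourhood of $z$.
\end{lemma}

\begin{proof}
The maximal ideal of $\cO_{X',z}$ is generated by the roots of $t_1,\dots,t_c$, so this ring is regular of dimension $c$. The scheme $Z(t)$ is flat over $X$ of relative dimension $r+nd$, and $X'$ is cut out in it by $r+nd$ equations. Hence $Z(t)$ is regular at $z$. By excellence it is regular near $z$, and by flatness it is admissible there.

Put $x_i=[s_i]^mv_i$ for $i\leq r$, so that $t_i=w_n(x_i)$ for all $i$. Condition $(2)$ holds by construction, and $(1)$ follows from Lemma~\ref{lem:generators}. For $(3)$, assume $n\geq1$ and write $p=\sum_{i\leq c}a_it_i$ in $\cO_{X,x}$. By Lemma~\ref{lem:generators}, $a_i=w_n(\alpha_i)$ for some Witt vectors $\alpha_i$ over $\cO_{Z(t),z}$. Then
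$$
\xi:=p-\sum_{i\leq c}\alpha_ix_i
$$
satisfies $w_n(\xi)=0$. The vectors $x_1,\dots,x_c$ vanish in $W_{n+1}(\kappa(z))$, where $\xi$ is therefore equal to $p=(0,1,0,\dots)$. So $\xi_1$ is invertible near $z$.
\end{proof}

Let $Z$ be a regular, $N$-perfect open neighbourhood of $z$ in $Z(t)$. Since $X'$ is finite over $X$, we may shrink $X$ so that $X'$ is regular and contained in $Z$. We call $(Z,z)$ a \emph{chart} at $x$.

\begin{theorem}
\label{thm:rep}
For each $N\geq1$ there is an algebraic stack $X_N$ over $X$, unique up to an essentially unique isomorphism, such that:
\begin{enumerate}
\item[$(i)$] $X_N$ is regular, is flat and of finite type over $X$, has finite diagonal, and is isomorphic to $X$ over $U_N$;
\item[$(ii)$] an admissible $X$-scheme lifts to $X_N$ if and only if it is $N$-perfect.
\end{enumerate}
It has the following further properties:
\begin{enumerate}
\item[$(iii)$] in the situation of a chart, $Z\to X_N$ is smooth and surjective, and $X'\to X_N$ is finite, flat and surjective;
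\item[$(iv)$] $X_N$ is proper over $X$, with coarse moduli space $X$;
\item[$(v)$] above a point of characteristic $p$ at which $D$ has $r$ branches, the geometric stabilizer has exactly $m^r$ points.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose that two stacks satisfy $(i)$ and $(ii)$. A smooth atlas of either is $N$-perfect, hence lifts to the other. Lemma~\ref{lem:extension} then gives mutually inverse morphisms, unique up to unique $2$-isomorphism. Since $(i)$ and $(ii)$ are stable under \'etale base change, local solutions glue. So we may assume that there is a chart $Z$.

Put $\Gamma=Z*Z$. By Proposition~\ref{prop:smooth} and symmetry, both projections $\Gamma\to Z$ are smooth. Hence $\Gamma$ and $\Gamma\times_Z\Gamma$ are admissible, and the unit, inverse and composition of the groupoid $Z\times_XZ$ lift uniquely to $\Gamma$. The groupoid axioms hold because they hold over $U_N$. We set
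$$
X_N:=[Z/\Gamma].
$$
This stack is regular, and flat of finite type over $X$, because $Z$ is. Its diagonal is finite because $\Gamma\to Z\times_XZ$ is. Over $U_N$, the map $Z\to X$ is smooth and surjective and $\Gamma=Z\times_XZ$. This proves $(i)$.

An admissible scheme which lifts to $X_N$ maps to $Z$ \'etale locally, so it is $N$-perfect. Conversely, if $T$ is $N$-perfect, then $T*Z\to T$ is smooth and surjective by Proposition~\ref{prop:smooth}. As $T*Z$ maps to $Z$, the scheme $T$ lifts to $X_N$ by Lemma~\ref{lem:extension}. This proves $(ii)$.

The scheme $X'\times_{X_N}Z$ is smooth over $X'$, hence regular. It is finite over $X'\times_XZ$, hence over $Z$. Over the dense open subset $Z_{U_N}$ it is flat and surjective. So it is surjective over $Z$, and each of its components dominates a component of $Z$. A finite morphism of regular schemes with the latter property is flat. This proves $(iii)$.

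It follows that $X_N$ is proper over $X$, with finite geometric fibers. Its coarse moduli space, which exists by the Keel--Mori theorem \cite{conrad}, is reduced, finite and birational over the normal scheme $X$. Hence it equals $X$.

For $(v)$, we use \eqref{eq:theta} with $T=Z$ and the tautological solution. At a geometric point over $z$ we have $s_i=0$, $v_i=1$ and $\xi_0=0$. The automorphisms of this point are the solutions of $[g_i]^m=1+\xi a_i$ for $i\leq r$ and $\xi a_i=0$ for $i>r$. The components of index $0$ give $g_i^m=1$, and then all the $a_i$ vanish by Lemma~\ref{lem:xi}~$(ii)$.
\end{proof}

\begin{remark}
\label{rem:functorial}
By Remark~\ref{rem:sorites} and Lemma~\ref{lem:extension}, there are canonical maps $X_{N'}\to X_N$ when $N$ divides $N'$. In the same way, if $(Y,E)$ is another pair, a morphism $f:Y\to X$ with $f^{-1}(D)\subseteq E$ as sets induces $Y_N\to X_N$. The formation of $X_N$ commutes with \'etale base change, localization and strict henselization. When $N$ is invertible on $X$, the stack $X_N$ is the usual stack of $N$-th roots of the branches of $D$.
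\end{remark}


\section{Weakly tame stacks and perfectoid rings}
\label{sec:universal}

\begin{definition}
A \emph{modification} of $(X,D)$ is an admissible algebraic stack $\cY$, proper over $X$, with finite diagonal and coarse moduli space $X$, such that $\cY\to X$ is an isomorphism over some large open subset.
\end{definition}

The stacks $X_N$ are modifications. Others are obtained as follows.

\begin{lemma}
\label{lem:normalization}
Let $\cM$ be an algebraic stack, proper over $X$ with finite diagonal, whose geometric fibers have finitely many points. Let $f:U\to\cM$ be a section over a large open subset. Then there is a modification $\cY$, isomorphic to $X$ over $U$, and a finite morphism $\cY\to\cM$ extending $f$. In particular, the stabilizers of $\cY$ are subgroup schemes of those of $\cM$.
\end{lemma}

\begin{proof}
The map $U\to\cM_U$ is finite, because the diagonal is. Let $\cY$ be the normalization of $\cM$ in $U$. It is normal, it contains $\cY_U=U$ as a dense open substack, and it is finite over $\cM$ by excellence. Its coarse moduli space is reduced, finite and birational over $X$, so it is $X$.
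\end{proof}

\begin{lemma}
\label{lem:local}
Assume that $X=\Spec(R)$ is strictly local, and let $k$ be an algebraic closure of its residue field. Let $\cY$ be a modification, and let $I$ be the stabilizer of a $k$-point of its closed fiber.
\begin{enumerate}
\item[$(i)$] There is a finite flat surjection $\Spec(C)\to\cY$ with $C$ finite over $R$.
\item[$(ii)$] The \'etale fundamental group of $\cY$ is $I(k)$. The universal cover of $\cY$ has a single closed point, with geometric stabilizer $I^0$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(i)$ There is a flat, quasi-finite surjection from an affine scheme to $\cY$ \cite[\S2]{conrad}. This scheme is quasi-finite over the henselian ring $R$ and meets the closed fiber, so it has a nonempty open and closed part $\Spec(C)$ which is finite over $R$. The map $\Spec(C)\to\cY$ is flat, and it is finite because the diagonal is. Its image is open and contains the closed point, so it is surjective.

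$(ii)$ The fiber powers of $\Spec(C)$ over $\cY$ are finite over $R$. Their categories of finite \'etale covers are therefore unchanged by base change to $k$, and by descent the same holds for $\cY$. It remains to note that $(\cY_k)_{\mathrm{red}}$ is the classifying stack of $I$.
\end{proof}


\subsection{Perfectoid points}
\label{subsec:perfectoid}

Perfectoid rings are understood in the sense of \cite[Def.~3.5]{bms}. We use the following facts.

\begin{enumerate}
\item[(P1)] Let $B$ be a $p$-torsion free normal ring, containing an element $\varpi$ with $\varpi^p\in pB^\times$, such that Frobenius is surjective on $B/p$. Then the $p$-adic completion $\widehat B$ is perfectoid. Indeed, normality makes the Frobenius $B/\varpi\to B/\varpi^p$ injective, and \cite[Lemma~3.10]{bms} applies.
\item[(P2)] Every perfectoid ring $A$ has a $p$-complete arc cover $A\to A'$, where $A'$ is perfectoid and is a product of $p$-complete valuation rings with algebraically closed fraction fields. The $p$-completed tensor powers of $A'$ over $A$ are perfectoid \cite[\S\S2.1--2.2]{cs}.
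\item[(P3)] For such a cover, $A$ is the equalizer of $A'\rightrightarrows A'\widehat\otimes_AA'$ \cite[Prop.~8.10]{bs}. Finite projective $A$-modules are equivalent to finite projective $A'$-modules with a descent datum relative to the completed tensor powers \cite[Cor.~4.2]{ito}.
\end{enumerate}

The next result says that perfectoid rings do not see infinitesimal stabilizers.

\begin{proposition}
\label{prop:perfectoid}
Let $X=\Spec(R)$ be strictly local of residue characteristic $p>0$. Let $\cW$ be a modification which is an isomorphism over $X[1/p]$ and whose stabilizers are infinitesimal. If $B$ is a $p$-torsion free $R$-algebra such that $\widehat B$ is perfectoid, then $\Spec(B)\to X$ lifts to $\cW$.
\end{proposition}

\begin{proof}
For an $R$-algebra $A$, let $\cW(A)$ be the groupoid of lifts of $\Spec(A)\to X$. By assumption, $\cW(L)$ is equivalent to a point for every algebraically closed field $L$ over $R$.

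Choose $\Spec(C)\to\cW$ as in Lemma~\ref{lem:local}. A stack with a finite flat cover by a scheme is a quotient stack \cite[Thm.~2.14]{ehkv}, so $\cW=[E/\GL_h]$ for a separated algebraic space $E$. The space $E\times_{\cW}\Spec(C)$ is a $\GL_h$-torsor over $\Spec(C)$, hence affine, and it is finite and surjective over $E$. By Chevalley's theorem, $E$ is affine. Thus an object of $\cW(A)$ consists of a projective $A$-module of rank $h$ and a section of the corresponding twist of $E$, which is an affine $A$-scheme. By (P3), the functor $\cW$ satisfies descent along the covers in (P2).

Let $A$ be a perfectoid $R$-algebra. We claim that there is exactly one isomorphism between any two objects of $\cW(A)$. The isomorphisms form a finite $A$-scheme $J$. If $\Lambda$ is a valuation ring over $A$ with algebraically closed fraction field $L$, then $J(\Lambda)=J(L)$ is a point. As $J$ is affine, it has exactly one point in any product of such rings. Now take $A\to A'$ as in (P2). Then $J(A')$ is a point, and $J(A'\widehat\otimes_AA')$ has at most one element, by (P2) and (P3) applied to $A'\widehat\otimes_AA'$. So $J(A)$ is a point by (P3), as claimed.

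Take now $A=\widehat B$. Since $\Spec(C)\to X$ is finite and surjective, there is an $R$-homomorphism from $C$ to each factor of $A'$, hence to $A'$. This gives an object of $\cW(A')$. By the claim, applied to the completed tensor powers, it carries a unique descent datum. So $\cW(\widehat B)$ is not empty.

Finally $B=\widehat B\times_{\widehat B[1/p]}B[1/p]$, and finite projective modules can be glued along this square, by the theorem of Beauville and Laszlo \cite{bela}. Hence objects of $\cW$ can be glued. Both $\cW(B[1/p])$ and $\cW(\widehat B[1/p])$ are equivalent to a point, so $\cW(B)$ is not empty.
\end{proof}

The charts of subsection~\ref{subsec:rep} supply rings $B$ of this kind. Assume that $X=\Spec(R)$ is local, of residue characteristic $p>0$, and that $D$ has strict normal crossings. Fix $t_1,\dots,t_d$ as in that subsection, and fix $m$. For $n\geq1$, let $(Z_n,z_n)$ be a chart for $N=p^nm$. The substitution
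\begin{equation}
\label{eq:transition}
(s_i,v_i,x_i)\longmapsto(s_i^p,Fv_i,Fx_i)
\end{equation}
turns solutions of \eqref{eq:Z} of level $n+1$ into solutions of level $n$, and sends $z_{n+1}$ to $z_n$. So the local rings $O_n:=\cO_{Z_n,z_n}$ form an inductive system, and so do their henselizations $B_n$.

\begin{lemma}
\label{lem:tower}
Every element of $O_n/p$ becomes a $p$-th power in $O_{n+1}/p$, and likewise for $B_n$. The ring $\varinjlim B_n$ is $p$-torsion free, and its $p$-adic completion is perfectoid.
\end{lemma}

\begin{proof}
The rings $O_n/p$ and $B_n/p$ are generated over their $p$-th powers by $R$ and the coordinates of $Z(t)$. At level $n+1$, the elements of $R$ become $p$-th powers modulo $p$ by Lemma~\ref{lem:generators}, and the coordinates do by \eqref{eq:transition}. The limit is a normal domain of characteristic zero, and it contains an element $\varpi$ as in (P1) by Lemma~\ref{lem:xi}~$(i)$.
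\end{proof}


\subsection{The universal property}

\begin{theorem}
\label{thm:universal}
Let $\cY$ be a modification of $(X,D)$. There is an $X$-morphism $X_N\to\cY$ for some $N$ if and only if $\cY$ is weakly tame and its stabilizers over $X\setminus D$ are connected.
\end{theorem}

\begin{proof}
Suppose that there is a morphism $X_N\to\cY$. To study the stabilizer $I$ above a given point, we may assume that $X$ is strictly local. The universal cover of $\cY$ is connected and normal, so its generic fiber is connected. Its pull-back to $X_N$ is therefore connected. By Lemma~\ref{lem:local}~$(ii)$ and Theorem~\ref{thm:rep}~$(v)$, the order of $I(k)$ divides $m^r$. This number is prime to $p$ when $p>0$, and it equals $1$ outside $D$.

We prove the converse in four steps.

\smallskip
\emph{Step 1: reduction to the local case.} A morphism $X_N\to\cY$ defined over a strict henselization of $X$ spreads out to an \'etale neighbourhood. By Lemma~\ref{lem:extension} and quasi-compactness, we may thus assume that $X=\Spec(R)$ is strictly local, of residue characteristic $p\geq0$. Let $(Z,z)$ be a chart for some $N$, and let $B$ be the henselization of $\cO_{Z,z}$, which is strictly henselian. It suffices to lift $\Spec(B)\to X$ to $\cY$. Indeed, such a lift spreads out to an \'etale neighbourhood of $z$. This neighbourhood is a smooth atlas of $X_N$, since its image is open and contains the closed point.

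\smallskip
\emph{Step 2: the \'etale part.} Let $\cY'\to\cY$ be the universal cover. Its degree $e$ is invertible in $R$, because $\cY$ is weakly tame. Let $Y'$ be the normalization of $X$ in the generic fiber of $\cY'$. Over the strict henselization of $X$ at any point outside $D$, the stack $\cY$ is simply connected by Lemma~\ref{lem:local}~$(ii)$. Hence $Y'\to X$ is \'etale outside $D$. By Abhyankar's lemma \cite[Thm.~2.3.2]{gm}, it is generically split by adjoining $e$-th roots of $t_1,\dots,t_r$. If $e$ divides $N$, these roots exist in $B$, by \eqref{eq:Z}. In that case $\cY'$ splits over the generic point of $\Spec(B)$.

\smallskip
\emph{Step 3: residue characteristic zero.} Here the stabilizer of the closed point of $\cY'$ is trivial, so all stabilizers of $\cY'$ are trivial and $\cY'=Y'$. Take $N=e$. As $B$ is normal, Step~2 gives a map $\Spec(B)\to Y'\to\cY$. By Step~1, the theorem is now proved for all pairs over $\Q$.

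\smallskip
\emph{Step 4: residue characteristic $p>0$.} By Step~3, applied to $X[1/p]$, there is an $N=p^nm$ such that $X_N[1/p]$ maps to $\cY$. We may assume that $e$ divides $N$ and that $n\geq1$. With the notation of Lemma~\ref{lem:tower}, we obtain a section of $\cY\times_X\Spec(B_n)$ over $B_n[1/p]$. Apply Lemma~\ref{lem:normalization} to the pair $(\Spec(B_n),\emptyset)$. It gives a modification $\cW$ of this pair, which is an isomorphism over $B_n[1/p]$, and a representable morphism $\cW\to\cY$.

We claim that the stabilizers of $\cW$ are infinitesimal. The pull-back of $\cY'$ to the normal stack $\cW$ is generically split by Step~2, hence split. So $\cW\to\cY$ factors through $\cY'$, and the stabilizer of the closed point of $\cW$ is infinitesimal. Suppose that a point of $\cW$ over an algebraically closed field $L$ has an automorphism $\gamma$ of prime order $\ell$. Then $L$ has characteristic $p$, and $\ell\neq p$ because $\cY$ is weakly tame. Using a finite flat cover of $\cW$, we extend this point to a valuation ring $\Lambda$ of $L$ whose closed point maps to the closed point of $\cW$. The schematic closure of $\langle\gamma\rangle$ in the automorphism group scheme is finite flat of order $\ell$ over $\Lambda$, hence \'etale. Its special fiber is contained in an infinitesimal group scheme, which is absurd.

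By Proposition~\ref{prop:perfectoid} and Lemma~\ref{lem:tower}, the spectrum of $\varinjlim_{n'} B_{n'}$ lifts to $\cW$. Since $\cW$ is of finite presentation, $\Spec(B_{n'})$ lifts to $\cW$, hence to $\cY$, for some $n'\geq n$. We conclude by Step~1.
\end{proof}

\begin{corollary}
\label{cor:valuative}
Let $\cM$ be a weakly tame algebraic stack of finite type over $X$, with finite diagonal and coarse moduli space $M$. Let $f:X\setminus D\to\cM$ be a section whose image in $M$ extends to $X$. Then, for some $N$, the pull-back of $f$ extends to a morphism $X_N\to\cM$, unique up to unique isomorphism.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:normalization} to $\cM\times_MX$, and then Theorem~\ref{thm:universal}. Uniqueness follows from Lemma~\ref{lem:extension}.
\end{proof}

If $X$ is a trait with closed point $D$ and $\cM$ is proper, the condition on $M$ is automatic. We then get the counterpart for weakly tame stacks of the valuative criterion of \cite{bv}. In contrast with that criterion, the extension is not asserted to be representable.


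\section{Wild torsors with respect to a divisor}
\label{sec:torsors}

\subsection{Proof of Theorem~\ref{thm:intro}}

The general properties of $X_N$ are given by Theorem~\ref{thm:rep} and Remark~\ref{rem:functorial}, and part $(ii)$ is Theorem~\ref{thm:universal}. It remains to prove $(i)$. There, saying that $P$ extends to $X_N$ means that its pull-back to $X_N\times_XU$ does.

We shall use Moret-Bailly's purity theorem \cite[Lemme~2]{mb}, \cite[Thm.~7.1.3]{cs}. It states that, on a noetherian regular scheme, torsors under a finite flat group scheme extend uniquely across closed subsets of codimension at least two.

\begin{proof}[Proof of Theorem~\ref{thm:intro}~$(i)$]
Uniqueness is Lemma~\ref{lem:extension} for the classifying stack of $G$. Let $\eta\notin U$ be a point of codimension one, and let $S$ be the strict henselization of $X$ at $\eta$, with the induced divisor.

Suppose that $P$ extends to $X_N$. Then $P^{\et}_\eta$ extends to a finite \'etale cover of $S_N$. By Lemma~\ref{lem:local}~$(ii)$ and Theorem~\ref{thm:rep}~$(v)$, the fundamental group of $S_N$ has order $m$ if $\eta\in D$, and is trivial otherwise. So the condition is necessary.

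Conversely, suppose that it holds. Then $P^{\et}_\eta$ extends to a $G/G^0$-torsor over the stack $\cS$ of $e$-th roots of the closed point of $S$, where $e$ is invertible on $S$, and $e=1$ if $\eta\notin D$. Let $\cM\to\cS$ be the gerbe of liftings of this torsor to a $G$-torsor. It is proper over $S$ with finite diagonal, and each of its geometric fibers has one point. The stabilizer of its closed point is an extension of $\mu_e$ by an infinitesimal group scheme. The torsor $P$ defines a section of $\cM$ over the generic point. By Lemma~\ref{lem:normalization} and Theorem~\ref{thm:universal}, this section extends to a morphism $S_N\to\cM$ for some $N$. So $P$ extends to $S_N$.

There are finitely many points $\eta$, and we take a common multiple $N$ of the integers so obtained. Spreading out and using Lemma~\ref{lem:extension}, we extend $P$ to the preimage in $X_N$ of an open subset of $X$ containing all points of codimension one. A smooth atlas of $X_N$ is regular and flat over $X$, so $P$ extends to the whole atlas by purity. By Lemma~\ref{lem:extension}, it extends to $X_N$.
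\end{proof}

In particular, the equivalence proved in \cite[Theorem~2.8]{gz} for linearly reductive groups has the following counterpart for a much larger class of groups.

\begin{corollary}
\label{cor:equivalence}
Assume that $X$ is a $\Z_{(p)}$-scheme, and put $U=X[1/p]\setminus D$. Let $G$ be a finite flat group scheme over $X$. Assume either that the fibers of $G$ in characteristic $p$ are connected, or that they have no geometric point of order $p$ and $D$ contains the support of $X\otimes\F_p$. Then restriction gives an equivalence of categories
$$
\varinjlim_N\Tors_{\fppf}(X_N,G)\longrightarrow\Tors_{\fppf}(U,G).
$$
\end{corollary}

Pulling back along \eqref{eq:kummer}, we obtain an Abhyankar lemma in which the conclusion is an exact statement at a finite level, with no almost mathematics.

\begin{corollary}
\label{cor:abhyankar}
Assume that $X=\Spec(R)$ is local of residue characteristic $p>0$. Let $t_1,\dots,t_d$ consist of a regular system of parameters followed by lifts of a $p$-basis of the residue field, and let $D=\dv(t_1\cdots t_r)$, with $r\leq\dim R$. A torsor satisfying the condition of Theorem~\ref{thm:intro}~$(i)$ extends to an fppf torsor over the regular ring
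$$
R\big[t_1^{1/N},\dots,t_r^{1/N},t_{r+1}^{1/p^n},\dots,t_d^{1/p^n}\big]
$$
for some $N=p^nm$.
\end{corollary}

\begin{example}
\label{ex:alpha}
Let $K$ be a finite extension of $\Q_p(\zeta_p)$, with ring of integers $O$ and uniformizer $\pi$, such that $\pi^2$ divides $\zeta_p-1$. Let
$$
G=\Spec O[y]\Big/\Big(\frac{(1+\pi y)^p-1}{\pi^p}\Big),
$$
with the group law for which $1+\pi y$ defines a homomorphism $G\to\mu_p$. The generic fiber of $G$ is $\mu_p$ and its special fiber is $\alpha_p$. Let $P=\Spec K(\pi^{1/p})$. The inertia group of a log flat $G$-torsor would be a diagonalizable subgroup of $\alpha_p$ \cite[Prop.~3.2]{gz}, so such a torsor is an fppf torsor. Since $\pi\notin O^\times K^{\times p}$, the torsor $P$ has no log flat extension as a $G$-torsor. By Corollary~\ref{cor:equivalence}, it extends to a Witt root stack of $\Spec(O)$, as does every $G$-torsor over $K$.
\end{example}


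\subsection{Cohomology of the generic fiber}

From now on $X$ is a $\Z_{(p)}$-scheme and $D$ is empty. For commutative groups, Corollary~\ref{cor:equivalence} holds in all degrees.

\begin{theorem}
\label{thm:cohomology}
Let $G$ be a commutative finite flat group scheme over $X$ whose fibers in characteristic $p$ are connected. Then, for every $i$, restriction induces an isomorphism
$$
\varinjlim_nH^i_{\fppf}(X_{p^n},G)\longrightarrow H^i_{\et}(X[1/p],G).
$$
\end{theorem}

\begin{proof}
The assertion can be checked on Zariski stalks over $X$. So we may assume that $X=\Spec(R)$ is local of residue characteristic $p$. The order of $G$ is then a power of $p$.

Let $B$ be a $p$-torsion free $R$-algebra with perfectoid completion. We first show that
\begin{equation}
\label{eq:vanishing}
H^i_{\fppf}(B,G)\simeq H^i_{\fppf}(B[1/p],G)\qquad\text{for all } i.
\end{equation}
This means that the cohomology with supports in $\{p=0\}$ vanishes. By the theorems stated in \cite[\S1.2]{cs}, this cohomology with supports is the same for $B$ and $\widehat B$, and it satisfies $p$-complete arc hyperdescent on perfectoid rings. It thus suffices to prove \eqref{eq:vanishing} for a product $A$ of valuation rings as in (P2).

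The connected components of $\Spec(A)$ and of $\Spec(A[1/p])$ are spectra of valuation rings with algebraically closed fraction fields. Over such a ring every fppf cover splits. So both sides vanish for $i>0$. For $i=0$, write $A=A_0\times A_p$ according to the characteristic of the factors. Then $G(A_p)=0$ by connectedness, and $G(A_0)=G(A_0[1/p])$ because $A_0$ is integrally closed in $A_0[1/p]$. This proves \eqref{eq:vanishing}.

Let $O_n$ be as in Lemma~\ref{lem:tower}, with $m=1$. Let $O_n^j$ be the ring of the $(j+1)$-fold fiber power of $\Spec(O_n)$ over $X_{p^n}$. The map $\Spec(O_n)\to X_{p^n}$ is a filtered limit of smooth atlases. Hence there is a spectral sequence
$$
H^i_{\fppf}(O_n^j,G)\Longrightarrow H^{i+j}_{\fppf}(X_{p^n},G),
$$
and a similar one after inverting $p$. By \eqref{eq:vanishing}, it suffices to check that $\varinjlim_nO_n^j$ satisfies the hypotheses of (P1). The rings $O_n^j$ are regular and flat over $O_n$, so only the surjectivity of Frobenius is at issue.

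Choose primitive vectors $\xi$ over $O_n$ and $\xi^+$ over $O_{n+1}$. By \eqref{eq:theta}, $O_n^j$ is a localization of a polynomial ring over $O_n$. Its variables are the components of Witt vectors $a$, each characterized by an equation $\xi a=x_i'-x_i$. Let $a^+$ be the corresponding vector at level $n+1$. By \eqref{eq:transition}, we have $\xi a=F(\xi^+)F(a^+)$ over $O_{n+1}^j$. By Lemma~\ref{lem:xi}~$(ii)$ and normality, $F(\xi^+)=\xi u$ for some $u\in W_n(O_{n+1})$, and therefore $a=u\,F(a^+)$. Modulo $p$, the components of $a$ are thus polynomials in $p$-th powers, with coefficients in $O_{n+1}$. By Lemma~\ref{lem:tower}, every element of $O_n^j/p$ becomes a $p$-th power in $O_{n+2}^j/p$.
\end{proof}


\subsection{Regular covers of projective schemes}

Let $O$ be as in Theorem~\ref{thm:intro2}, with uniformizer $\pi$. Let $X$ be a connected regular scheme, projective and flat of relative dimension $e$ over $O$. The covers \eqref{eq:kummer} depend on local coordinates and do not glue. We now replace them by a global cover.

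\begin{proposition}
\label{prop:cover}
For each $n\geq1$ there is a finite flat surjection $X'\to X$ such that $X'$ is regular and $p^n$-perfect.
\end{proposition}

We need two lemmas.

\begin{lemma}
\label{lem:anychart}
Let $t=(t_1,\dots,t_d)$ be any functions on an affine open subset of $X$, and form $Z(t)$ with $N=p^n$. Then every $p^n$-perfect open subscheme $T$ of the normalization of $Z(t)$ is regular.
\end{lemma}

\begin{proof}
We may assume that $X$ is this affine open subset. Let $Z\to X_N$ be a smooth atlas. The scheme $T\times_{X_N}Z$ is smooth over $T$, hence admissible. It is finite over $T\times_XZ$, and equal to it over $U_N$. So it is an open subscheme of $Z*Z(t)$, which is smooth over $Z$ by Proposition~\ref{prop:smooth}. Hence $T\to X_N$ is smooth.
\end{proof}

\begin{lemma}
\label{lem:bertini}
Let $S_0$ be a closed subscheme of a projective space over an algebraically closed field, and let $\Sigma\subseteq S_0$ be closed of dimension less than $b$. There are linear forms $\ell_1,\dots,\ell_b$ without common zero on $\Sigma$, whose classes in $\mathfrak m_s/\mathfrak m_s^2$ are linearly independent at every closed point $s\in S_0$ where they all vanish.
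\end{lemma}

\begin{proof}
At a point $s$ of embedding dimension $\varepsilon$, lying in $\mathfrak m_s^2$ imposes $\varepsilon+1$ independent conditions on a linear form. The set of such points has dimension at most $\varepsilon$. So a general $\ell_1$ lies in no $\mathfrak m_s^2$, and it vanishes on no component of $\Sigma$. We continue by induction with $S_0\cap\{\ell_1=0\}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cover}]
Embed $X$ in a projective space over $O$, with coordinates $u_0,\dots,u_M$. Let $Q$ be its homogeneous coordinate ring, graded so that the $u_k$ have degree $p^n$. Let $\tau_1,\dots,\tau_h$ be the list consisting of the $u_k$, the $\pi u_k$, and $e+1$ copies of $0$. Put
$$
\widetilde Q=Q[x_{i,j}:1\leq i\leq h,\ 0\leq j\leq n]\big/\big(w_n(x_i)-\tau_i\big)_{1\leq i\leq h},\qquad\deg x_{i,j}=p^j.
$$
This ring is finite and free over the polynomial ring over $Q$ in the $b:=nh$ variables $x_{i,j}$ with $j\geq1$. Let $S$ be the normalization of $\Proj\widetilde Q$. It is projective and flat over $O$, of pure relative dimension $e+b$. It maps to $X$ outside the common zero locus of the $u_k$, and this locus meets the special fiber in dimension at most $b-1$.

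Fix $k$, and let $i_0$ be the index of $u_k$ in the list. Consider the open subset of $\Proj\widetilde Q$ where the Witt vector $x_{i_0}$ is invertible. On the special fiber, this is the locus $u_k\neq0$. On this open subset we normalize $x_{i_0,0}=1$ and put $y_i=x_i/x_{i_0}$. The equations become
$$
w_n(y_i)=\tau_i/u_k\qquad(i\neq i_0),
$$
and the remaining $n$ components of $x_{i_0}$ are free variables. So we have an open subscheme of $Z(t)\times\mathbb A^n$, where $t=(\tau_i/u_k)_{i\neq i_0}$.

These functions include $\pi$ and the affine coordinates. As the residue field of $O$ is perfect, they are $p$-generators. By Lemma~\ref{lem:generators}, condition $(1)$ of Definition~\ref{def:perfect} holds on the normalization of $Z(t)$. Condition $(3)$ holds wherever $y_{i,1}$ is invertible for one of the $e+1$ indices $i$ at which $0$ was listed. These $y_{i,1}$ are among the coordinates of the affine space over which $Z(t)$ is finite. So their common zero locus in the special fiber of $Z(t)\times\mathbb A^n$ has dimension at most $(e+b)-(e+1)=b-1$.

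Letting $k$ vary and using Lemma~\ref{lem:anychart}, we obtain an open subscheme $S^\circ\subseteq S$ which is regular and $p^n$-perfect over $X$, and whose complement meets the special fiber in dimension less than $b$.

Embed $S$ in a projective space, and apply Lemma~\ref{lem:bertini} to its geometric special fiber and this complement. The resulting linear forms lift to a finite unramified extension $O'$ of $O$. Let $X'\subseteq S_{O'}$ be their zero scheme, which is not empty. It is proper over $O$, and its special fiber lies in $S^\circ_{O'}$, so $X'\subseteq S^\circ_{O'}$. At each closed point of $X'$, the forms are part of a regular system of parameters of $S_{O'}$. Hence $X'$ is regular, of dimension $e+1$ at every closed point.

The morphism $X'\to X$ is proper. It is also affine, since the loci $u_k\neq0$ in $S$ are affine. So it is finite. Being a finite morphism between regular schemes of the same local dimensions, it is flat. It is surjective because $X$ is connected. Finally $X'$ maps to $S^\circ$, so it is $p^n$-perfect.
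\end{proof}

Note that, by Lemma~\ref{lem:xi}~$(i)$, the divisor of $p$ on such an $X'$ is divisible by $p^n$.

\begin{proof}[Proof of Theorem~\ref{thm:intro2}~$(i)$]
Put $X^{(0)}=X$. Applying Proposition~\ref{prop:cover} to each connected component, choose inductively a regular finite flat cover $X^{(j+1)}$ of $X^{(j)}$ which is $p$-perfect over it. Write $\dv(p)=pE$ on $X^{(1)}$, and cover $X$ by affine open subsets over which $E$ is principal. Let $A_j$ be the ring of $X^{(j)}$ over one of them. The cokernel of Frobenius on $A_{j+1}/p$ commutes with \'etale localization. So, by condition $(1)$, every element of $A_j$ is a $p$-th power in $A_{j+1}/p$. Now (P1) applies to $\varinjlim A_j$.
\end{proof}

Proposition~\ref{prop:cover} and Corollary~\ref{cor:equivalence} also give a global form of Corollary~\ref{cor:abhyankar}.

\begin{corollary}
\label{cor:global}
Let $G$ be a finite flat group scheme over $X$ with connected fibers in characteristic $p$. Every $G$-torsor over $X[1/p]$ extends to an fppf torsor after pull-back to some regular scheme which is finite, flat and surjective over $X$.
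\end{corollary}


\subsection{Galois covers of $p$-power degree}

To apply Corollary~\ref{cor:global} to a Galois cover, we need a model of its group with connected special fiber. Such models exist over sufficiently ramified bases. The construction below is a variant of Larson's \cite{larson}.

\begin{proof}[Proof of Theorem~\ref{thm:intro2}~$(ii)$]
Let $\Pi$ be the Galois group, of order $p^n>1$, and let $\mathfrak a$ be the augmentation ideal of $\Z_p[\Pi]$. Its image in $\F_p[\Pi]$ is nilpotent, so $\mathfrak a^{p^n}\subseteq p\,\Z_p[\Pi]$. Let $\varpi=p^{1/p^n}$, and put
$$
L=\sum_{i\geq0}\varpi^{-i}\,\mathfrak a^i\,\Z_p[\varpi]\;\subseteq\;\Q_p(\varpi)[\Pi].
$$
The terms with $i\geq p^n$ are redundant, so $L$ is a lattice. The group $\Pi$ acts faithfully on $L$ and trivially on $L/\varpi L$.

The lattice $L$ is homogeneous for the $\Z/p^n\Z$-grading in which $\varpi$ has degree one. So it defines a vector bundle, with an action of $\Pi$, on the root stack $\cS=[\Spec\Z_p[\varpi]/\mu_{p^n}]$. Let $G$ be the schematic image of $\Pi\times\cS$ in the automorphism group of this bundle. After the faithfully flat base change to $\Z_p[\varpi]$, it is the closure of $\Pi$ in $\GL(L)$. Hence $G$ is a finite flat group scheme over $\cS$ with generic fiber $\Pi$. Its special fiber is connected, because every element of $\Pi$ reduces to the identity.

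By Proposition~\ref{prop:cover}, $X$ has a regular finite flat cover $X''$ on which the divisor of $p$ is divisible by $p^n$. This gives a morphism $X''\to\cS$. We conclude by applying Corollary~\ref{cor:global} to the components of $X''$ and the pull-back of $G$.
\end{proof}

\begin{remark}
The limit argument in Theorem~\ref{thm:universal} gives no bound on $N$. The least $n$ for which a torsor extends to $X_{p^n}$ is a measure of its wildness, and it would be interesting to compare it with the ramification filtration.
\end{remark}


\end{document}
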